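\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{example}{Example}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{\textbf{Remark}}[section]

\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\Per{\mathcal{P}}
\def\div{{\rm div}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sessile Crystals under Gravity]{On the Convexity and Uniqueness of Sessile Crystals under Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Almgren's convexity question for a crystal in $\R^3$ which rests on a table under gravity. No symmetry of the surface tension and no bound on the volume are assumed. We first reduce the equilibrium condition, by means of an identity of Minkowski type, to a scalar equation which obeys a comparison principle. We then show that, for a smooth elliptic tension, every stable equilibrium of genus zero is strongly convex and is determined by its volume. Consequently the minimizer is convex and unique up to translations, for every volume, whenever the weightless crystal does not overhang its base. Under the same condition a convex minimizer exists for every convex tension, including the crystalline ones.
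\end{abstract}

\maketitle

\section{Introduction}

The sessile drop is one of the oldest problems in capillarity: what shape does a given volume of liquid take on a horizontal table? For the isotropic surface tension the answer is contained in the works of Gonzalez \cite{Go}, Wente \cite{We} and Finn \cite{Fi}. The drop is convex, and it is unique up to horizontal translations. The proofs first establish rotational symmetry and then analyze an ordinary differential equation.

For a crystal the surface tension depends on the normal, and the symmetry is lost. Without gravity the optimal shape is a truncated Wulff shape, as was found by Winterbottom \cite{Wi}. With gravity, Avron, Taylor and Zia \cite{ATZ} solved the planar problem in 1983, and obtained qualitative results in $\R^3$. The convexity of such a crystal is the basic physical case of a question attributed to Almgren, see \cite{Mc} and \cite{FM}: is a volume constrained minimizer of an anisotropic surface energy plus a convex potential convex? The uniqueness question is raised along with it in \cite{Mc}.

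The planar case of these questions was treated by McCann \cite{Mc}, De Philippis-Goldman \cite{DG} and Indrei \cite{In}. In higher dimensions one has connectedness \cite{DG}, results for small volume \cite{FM}, \cite{In}, and results for large volume when the potential confines in all directions \cite{CaC}, \cite{LM}. For smooth convex potentials in $\R^3$, Indrei-Karakhanyan \cite{IK} give an alternative which leaves open the possibility of a finite critical mass. For the crystal on a table with arbitrary volume, the most general result known to us is due to Baer \cite{Ba}. He treats tensions of the form $\phi(h(\nu_1,\nu_2),\nu_3)$, and their analogues in higher dimensions. For these the horizontal sections of the Wulff shape are homothetic, and symmetrization leads again to a problem in one variable. The purpose of this paper is to treat tensions with no such structure.

\begin{definition}
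A surface tension is a convex, positively $1$-homogeneous function $\gamma:\R^3\to[0,\infty)$ which is positive away from the origin. It is called elliptic if it is smooth and ${\rm Hess}(\frac12\gamma^2)$ is positive definite away from the origin. Its Wulff shape is the convex body $W$ whose support function is $\gamma$.
\end{definition}

Let $\Pi=\{x_3=0\}$ be the table and $\R^3_+=\{x_3>0\}$. For a set $E\subset\R^3_+$ of finite perimeter, with reduced boundary $\partial^*E$ and outer unit normal $\nu$, the energy is
\begin{equation}\label{energy}
\E(E)=\int_{\partial^*E\cap\R^3_+}\gamma(\nu)\,d\mathcal{H}^2+\sigma\,\mathcal{H}^2(\partial^*E\cap\Pi)+\int_E x_3\,dx.
\end{equation}
The gravitational constant has been scaled to $1$. The adhesion coefficient is always taken in the range of partial wetting, $-\gamma(e_3)<\sigma<\gamma(-e_3)$. A \emph{minimizer} is a set which minimizes $\E$ among the sets of the same volume. Winterbottom's shape is
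$$W^+=(W+\sigma e_3)\cap\{z_3\geq0\}.$$

\begin{definition}\label{over}
We say that $W^+$ has no overhang if there is a vector $w$ with $w_3=1$ such that $z-z_3w\in W^+$ for all $z\in W^+$.
\end{definition}

In other words, $W^+$ lies over its base in some direction, which need not be vertical. For every elliptic tension this holds in a nonempty interval of coefficients $\sigma$ starting at $-\gamma(e_3)$. If $W$ is symmetric about $\Pi$, it holds for all $\sigma\leq0$. For a liquid it says that the contact angle is at most $\pi/2$. Our main result reads as follows.

\begin{theorem}\label{thm}
Assume that $W^+$ has no overhang, and let $v>0$.
\begin{itemize}
\item[(i)] If $\gamma$ is elliptic, then there is a minimizer of volume $v$, and it is unique up to horizontal translations. It is convex, and its free surface is smooth and strongly convex up to the contact line.
\item[(ii)] For an arbitrary surface tension $\gamma$ there is a convex minimizer of volume $v$.
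\end{itemize}
\end{theorem}

We deduce it from a statement which holds for every $\sigma$ and requires only stability, see Definition \ref{eqdef}.

\begin{theorem}\label{thm1}
Let $\gamma$ be elliptic. A stable equilibrium whose free surface has genus zero is convex, and its free surface is strongly convex up to the contact line. Two such equilibria of equal volume differ by a horizontal translation. If their volumes are different, then the larger one has the smaller Lagrange multiplier, and its wetted region contains a translate of the wetted region of the other.
\end{theorem}

\begin{remark}
For elliptic tensions, Definition \ref{over} is used only to show that minimizers have genus zero. If $W^+$ overhangs, Theorem \ref{thm1} says that a minimizer is convex unless its free surface has a handle. We have not been able to exclude handles in that case. Nor do we address Almgren's question for general convex potentials.
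\end{remark}

The starting point is Xia's treatment of the anisotropic Minkowski problem \cite{Xi}. There a convex surface is parametrized by its anisotropic normal $z\in\partial W$, and the matrix $\mathsf{R}[S]$ of its anisotropic principal radii is written as a linear operator applied to the anisotropic support function $S$, with $\mathsf{R}[1]=I$. For surfaces in $\R^3$, the anisotropic mean curvature $H=\tr\mathsf{R}[S]^{-1}$ satisfies
\begin{equation}\label{0eq}
\det\big(H\,\mathsf{R}[S]-I\big)=1.
\end{equation}
If $H$ is constant, this is the anisotropic Minkowski equation $\det \mathsf{R}[HS-1]=1$, a relative version of Bonnet's theorem on parallel surfaces. Under gravity we have $H=\mu-x_3$. Then the form $H\,dx-dz$ is not closed, and the parallel surface does not exist. However, its vertical component is still the differential of a function,
\begin{equation}\label{Y}
Y=\mu x_3-\tfrac12x_3^2-z_3.
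\end{equation}
It turns out that \eqref{0eq} yields an equation which involves only $Y$ and the normal, and in which gravity has a favorable sign.

Two difficulties have to be overcome. First, convexity is what we want to prove, so the normal cannot be used as a coordinate. We use instead $Y$ and the azimuth $\omega$ of the normal. This corresponds to the partial Legendre transform for the Monge-Amp\`ere equation, see \cite{Sch}. Stability forces $(\omega,Y)$ to be a global coordinate system. Here we count nodal domains of Jacobi fields, an idea familiar from \cite{CC}, \cite{RS} and from Ghomi's work \cite{Gh} on Wente's shadow problem. This is the only step where the genus matters. Second, the new equation is singular at the top of the crystal, where we have to return to \eqref{0eq}. We then compare the values of $Y$ at two points with equal normals. The argument is a form of the sliding method \cite{BN}, and a different two-point function was used for drops in \cite{DG}. Comparing the crystal with the Wulff shape controls the contact line, comparing it with itself gives convexity, and comparing two crystals gives uniqueness.

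\

The paper is arranged as follows. Section 2 collects the basic facts on minimizers and equilibria. In Section 3 we construct the coordinates and derive the equation. Section 4 contains the comparison principle and the proof of convexity. In Section 5 we prove uniqueness and finish the proofs of both theorems.

\

\noindent\textbf{Notation:} We write $x=(x',x_3)$ with $x'\in\R^2$, and likewise for other vectors. The symbol $|\cdot|$ stands for the volume of a set in $\R^3$ and the area of a set in $\Pi$. The cofactor matrix of $A$ is $\cof A$. Sets which differ by a null set are identified.

\section{Relative geometry of sessile crystals}

By the divergence theorem, the integral of $\nu$ over $\partial^*E\cap\R^3_+$ equals $\mathcal{H}^2(\partial^*E\cap\Pi)\,e_3$. Hence \eqref{energy} does not change if we replace $(W,\sigma)$ by $(W+\sigma e_3,0)$, or if we translate $W$ horizontally. From now on we therefore assume that
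$$\sigma=0,\qquad 0\in{\rm int}\,W,\qquad W^+=W\cap\{z_3\ge0\}.$$
We denote the first term of \eqref{energy} by $\Per(E)$. The wetted area is at most the free area, so $\Per(E)$ is comparable to the full perimeter of $E$. The energy and the volume are also unchanged if one shear $(x',x_3)\mapsto(x'+x_3c,x_3)$, $c\in\R^2$, is applied to both $E$ and $W$. Thus in Definition \ref{over} we may take $w=e_3$.

Let $\gamma$ be elliptic. The anisotropic normal of an oriented surface is $z=D\gamma(\nu)\in\partial W$. Its differential is an endomorphism of the tangent plane, whose trace $H$ is the anisotropic mean curvature.

\begin{definition}\label{eqdef}
An equilibrium is a nonempty bounded open set $E\subset\R^3_+$ whose free surface $\Sigma=\overline{\partial E\cap\R^3_+}$ is a smooth compact surface with boundary $\partial\Sigma=\Sigma\cap\Pi$, has $E$ on one side, and satisfies
\begin{equation}\label{EL}
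H=\mu-x_3\ \hbox{ on }\Sigma,\qquad z_3=0\ \hbox{ on }\partial\Sigma
\end{equation}
for some constant $\mu$. It is stable if the second variation $\mathcal{I}(\varphi,\varphi)$ of $\E-\mu|\cdot|$ is nonnegative for all normal velocities $\varphi$ with $\int_\Sigma\varphi=0$. We say that $\Sigma$ has genus zero if each of its components has genus zero.
\end{definition}

The boundary condition is Young's law. It implies $\nu\neq\pm e_3$ on $\partial\Sigma$, so $\Sigma$ meets $\Pi$ transversally. The second variation has the standard form (compare \cite{KP})
$$\mathcal{I}(\varphi,\varphi)=\int_\Sigma\big(a(\nabla\varphi,\nabla\varphi)-V\varphi^2\big)+\int_{\partial\Sigma}q\varphi^2,\qquad a=D^2\gamma(\nu)|_{T\Sigma}>0,$$
with smooth functions $V$ and $q$, whose expressions will not be needed. The linearization of $H+x_3$ is $-L$, where $L\varphi=\div(a\nabla\varphi)+V\varphi$. Horizontal translations preserve \eqref{EL}, while a vertical translation adds a constant to $H+x_3$. Therefore
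\begin{equation}\label{Jacobi}
\mathcal{I}(\nu\cdot e,\,\cdot\,)=0\ \hbox{ for horizontal }e,\qquad L\nu_3=-1.
\end{equation}

Let $B\subset\Pi$ be the wetted region of an equilibrium. On $\Sigma$ we have $H\nu_3\,d\mathcal{H}^2=dz_1\wedge dx_2+dx_1\wedge dz_2$. On the other hand, $\int_\Sigma(\mu-x_3)\nu_3=\mu|B|-|E|$. Stokes' theorem gives the balance of vertical forces,
\begin{equation}\label{force}
\mu|B|-|E|=\int_{\partial\Sigma}(z_1\,dx_2-z_2\,dx_1).
\end{equation}
In particular $\partial\Sigma\neq\emptyset$.

We next show that minimizers exist. For the standard facts on sets of finite perimeter we refer to \cite{Ma}.

\begin{proposition}\label{exist}
Let $\gamma$ be elliptic. For every $v>0$ there is a minimizer of volume $v$, and every minimizer is a stable equilibrium.
\end{proposition}

\begin{proof}
Let $\mathsf{e}(v)$ be the infimum of the energy at volume $v$. By scaling, $\mathsf{e}$ is continuous on $[0,\infty)$ with $\mathsf{e}(0)=0$. After a shear and a horizontal translation, the highest and the lowest point of $W$ lie on the vertical axis. Then $\gamma(\nu)\geq\gamma(\nu_3e_3)$, with strict inequality if $\nu'\neq0$. For $s>1$, the map $x\mapsto(sx',x_3)$ multiplies the volume and the potential energy of $E$ by $s^2$. By the convexity of $\gamma$, it changes $\Per(E)$ into $s^2\int\gamma(\nu'/s,\nu_3)<s^2\Per(E)$. Hence
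\begin{equation}\label{sub}
\E(E)>\frac{\mathsf{e}(v)}{v}\,|E|\qquad\hbox{whenever }0<|E|<v.
\end{equation}

Let $E_j$ be a minimizing sequence. Since $\int_{E_j}x_3$ is bounded, half of the volume of $E_j$ lies in a fixed slab $\{0<x_3<T\}$, $T\in\mathbb{N}$. Divide the slab into unit cubes. If each of them meets $E_j$ in volume at most $\delta\leq\frac12$, then the relative isoperimetric inequality gives $v/2\leq C\delta^{1/3}\Per(E_j)$. So some cube contains a definite amount of $E_j$. After horizontal translations, a subsequence converges locally in measure to a set $E$ with $0<|E|\leq v$. Choose $\varrho_j\to\infty$ such that $E_j\cap\{|x|<\varrho_j\}\to E$ in measure and $\mathcal{H}^2(E_j\cap\{|x|=\varrho_j\})\to0$. Cutting along these spheres, we get
$$\mathsf{e}(v)\geq\E(E)+\mathsf{e}(v-|E|).$$
By \eqref{sub} this forces $|E|=v$. Thus $E$ is a minimizer.

Let now $E$ be any minimizer and $m(\varrho)=|E\cap\{|x|>\varrho\}|$. Cutting $E$ along $\{|x|=\varrho\}$ and applying \eqref{sub} to the inner part, we find for almost every $\varrho$ that
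$$c\,m^{2/3}\leq\E(E\cap\{|x|>\varrho\})\leq\frac{\mathsf{e}(v)}{v}\,m-Cm'.$$
Since $m\to0$, it follows that $m$ vanishes for large $\varrho$. So $E$ is bounded.

We now use the regularity theory for volume constrained minimizers of smooth elliptic capillarity energies in $\R^n$. It asserts that the free surface is a smooth hypersurface with boundary, satisfying Young's law, outside a closed set of vanishing $\mathcal{H}^{n-3}$-measure. See \cite{SSA} for the interior and \cite{DM1}, \cite{DM2} for the contact line. For $n=3$ the exceptional set is empty. The first and second variations now show that $E$ is a stable equilibrium.
\end{proof}

The next lemma concerns Blaschke's shaking. For $E\subset\R^3_+$, let $u(x')$ be the length of the vertical slice of $E$ over $x'$, and put $E^{\downarrow}=\{0<x_3<u(x')\}$.

\begin{lemma}\label{shake}
Let $\gamma$ be any surface tension, and assume that $W^+$ has no overhang, with $w=e_3$. Then $\E(E^{\downarrow})\leq\E(E)$ for every set $E$ of finite volume and energy. The inequality is strict unless $E=E^{\downarrow}$.
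\end{lemma}

\begin{proof}
The potential energy decreases strictly unless $E=E^\downarrow$. So it suffices to show that $\Per(E^\downarrow)\leq\Per(E)$. The map $E\mapsto E^\downarrow$ is continuous in measure, and $\Per$ is lower semicontinuous. By polyhedral approximation of the union of $E$ and its mirror image, we may thus assume that $E$ is a bounded polyhedron without vertical faces. Then $u$ is continuous and piecewise affine.

Over a generic point of $\{u>0\}$, let $u_1<\dots<u_{2l}$ be the heights of the faces of $E$, and let $n_i=(-1)^i(-\nabla u_i,1)$. If $u_1=0$, the lowest face is not counted in $\Per$, and
$$\sum_{i\geq2}\gamma(n_i)\geq\gamma\Big(\sum_{i\geq2}n_i\Big)=\gamma(-\nabla u,1).$$
If $u_1>0$, take any $z\in W$. By assumption $\tilde z=(z',\min\{z_3,0\})\in W$. Hence
$$\sum_{i\geq1}\gamma(n_i)\geq\tilde z\cdot n_1+\sum_{i\geq2}z\cdot n_i=z\cdot(-\nabla u,1)-\tilde z_3\geq z\cdot(-\nabla u,1).$$
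Taking the supremum over $z$, we again obtain the lower bound $\gamma(-\nabla u,1)$. Integration over $\{u>0\}$ gives the claim.
\end{proof}

\begin{proposition}\label{genus}
If $\gamma$ is elliptic and $W^+$ has no overhang, then the free surface of every minimizer has genus zero.
\end{proposition}

\begin{proof}
Take $w=e_3$. By Lemma \ref{shake} we have $E=E^\downarrow$, so $\nu_3\geq0$ on $\Sigma$. At an interior zero of $\nu_3$ we would have $L\nu_3\geq0$, contrary to \eqref{Jacobi}. Thus $\nu_3>0$ in the interior. Since $E$ is a subgraph, the vertical projection embeds $\Sigma\setminus\partial\Sigma$ in the plane.
\end{proof}

\section{Formulation as an equation on a cylinder}

In Sections 3 and 4 the tension is elliptic. In order to treat crystals and the Wulff shape together, we consider oriented surfaces with $H=\mu-\varepsilon x_3$, where $\varepsilon\in\{0,1\}$. We put
$$Y=\mu x_3-\tfrac{\varepsilon}{2}x_3^2-z_3,\qquad\hbox{so that}\qquad dY=H\,dx_3-dz_3.$$
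For an equilibrium $\varepsilon=1$, and
\begin{equation}\label{H2}
H^2=\mu^2-2Y-2z_3\ \hbox{ on }\Sigma,\qquad Y=0\ \hbox{ on }\partial\Sigma.
\end{equation}

A point where $\nu=\pm e_3$ will be called a \emph{pole}. Away from the poles, $\nu$ is a positive multiple of $e_r+pe_3$, where
$$e_r=(\cos\omega,\sin\omega,0),\qquad e_\omega=(-\sin\omega,\cos\omega,0),\qquad(\omega,p)\in\mathbb{S}^1\times\R.$$
Let $\Phi(\omega,p)=\gamma(e_r+pe_3)$ and $\zeta=\Phi_p$. Then
$$z=(\Phi-p\zeta)e_r+\Phi_\omega e_\omega+\zeta e_3.$$
In particular $z_3=\zeta(\omega,p)$. The Hessian of $\gamma$ at $e_r+pe_3$, evaluated on $e_\omega$ and $e_3$, is the positive definite matrix
$$M=\begin{pmatrix}R&\zeta_\omega\\ \zeta_\omega&\zeta_p\end{pmatrix},\qquad R=\Phi_{\omega\omega}+\Phi-p\zeta.$$
We put $\Theta=\det M$. All of these are given functions of $(\omega,p)$, and subscripts on $\Phi$ and $\zeta$ always denote partial derivatives in these two variables.

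The tangent plane is spanned by $e_\omega$ and $e_3-pe_r$. We write
\begin{equation}\label{frame}
dx=\alpha\,e_\omega+dx_3\,(e_3-pe_r),\qquad dz=\beta\,e_\omega+dz_3\,(e_3-pe_r).
\end{equation}
Here $\alpha,dx_3$ is a coframe of the surface, and
\begin{equation}\label{beta}
\beta=R\,d\omega+\zeta_\omega\,dp,\qquad dz_3=\zeta_\omega\,d\omega+\zeta_p\,dp.
\end{equation}
Taking exterior derivatives in \eqref{frame}, we get the structure equations
\begin{align}
\alpha\wedge d\omega+dx_3\wedge dp&=0,& d\alpha&=p\,d\omega\wedge dx_3,\label{str1}\\
\beta\wedge d\omega+dz_3\wedge dp&=0,& d\beta&=p\,d\omega\wedge dz_3.\label{str2}
\end{align}
By \eqref{str1} there is a symmetric matrix $A$ with
$$d\omega=A_{11}\alpha+A_{12}\,dx_3,\qquad dp=A_{12}\alpha+A_{22}\,dx_3.$$
It is a positive multiple of the second fundamental form in this frame, and $H=\tr(MA)$.

\begin{proposition}\label{P1}
Near a point which is not a pole and where $d\omega\neq0$, the functions $(\omega,Y)$ are coordinates, and $d\omega\wedge dY$ is a positive multiple of $\alpha\wedge dx_3$. In these coordinates
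\begin{equation}\label{lambda}
H\alpha-\beta=\Theta\,p_Y\,d\omega-p_\omega\,dY,
\end{equation}
and $\det A$ has the sign of $p_Y$. Where $H\neq0$, the function $p=p(\omega,Y)$ satisfies
\begin{equation}\label{eq}
\big(\Theta(\omega,p)\,p_Y\big)_Y+p_{\omega\omega}+p+\frac{\varepsilon}{H^2}\,N(\omega,p,p_\omega,p_Y)=0,
\end{equation}
where
$$N=R+2\zeta_\omega p_\omega+\zeta_pp_\omega^2+2\Theta p_Y+\Theta\zeta_pp_Y^2>0.$$
\end{proposition}

\begin{proof}
From $H=\tr(MA)$ and \eqref{beta} we compute
$$dY=-(\zeta_\omega A_{11}+\zeta_pA_{12})\,\alpha+(RA_{11}+\zeta_\omega A_{12})\,dx_3.$$
Hence
$$d\omega\wedge dY=(RA_{11}^2+2\zeta_\omega A_{11}A_{12}+\zeta_pA_{12}^2)\,\alpha\wedge dx_3.$$
Since $M>0$, the first assertion follows. The assertion on $\det A$ follows from $\det A\;\alpha\wedge dx_3=d\omega\wedge dp=p_Y\,d\omega\wedge dY$.

Let $\lambda=H\alpha-\beta$. The definition of $H$ as a trace reads
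$$\beta\wedge dx_3+\alpha\wedge dz_3=H\,\alpha\wedge dx_3.$$
Therefore
\begin{equation}\label{Mink}
\lambda\wedge dY=\beta\wedge dz_3=\Theta\,d\omega\wedge dp.
\end{equation}
This is \eqref{0eq}, written in a form which does not require convexity. From \eqref{str1}, \eqref{str2} and $dH=-\varepsilon\,dx_3$ we also have
\begin{equation}\label{str3}
\lambda\wedge d\omega+dY\wedge dp=0,\qquad d\lambda=p\,d\omega\wedge dY+\varepsilon\,\alpha\wedge dx_3.
\end{equation}
Now \eqref{Mink} and the first equation of \eqref{str3} determine the two components of $\lambda$, and give \eqref{lambda}. Using \eqref{lambda} and \eqref{beta}, we obtain
$$H^2\,\alpha\wedge dx_3=(\lambda+\beta)\wedge(dY+dz_3)=N\,d\omega\wedge dY.$$
In particular $N>0$ where $H\neq0$. Finally, \eqref{lambda} gives
$$d\lambda=-\big((\Theta p_Y)_Y+p_{\omega\omega}\big)\,d\omega\wedge dY,$$
so the second equation of \eqref{str3} is \eqref{eq}.
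\end{proof}

\begin{example}\label{exam}
On $\partial W$ we have $x=z$ and $H=2$. Thus $\varepsilon=0$, $\mu=2$ and $Y=z_3$. Since $\zeta_p>0$, the pair $(\omega,Y)$ maps $\partial W$ with its two poles removed diffeomorphically onto $\mathbb{S}^1\times(-\gamma(-e_3),\gamma(e_3))$.
\end{example}

We now show that on a stable equilibrium of genus zero the coordinates are global as well.

\begin{lemma}\label{nodal}
Let $\Sigma$ be the free surface of a stable equilibrium, and assume that it has genus zero. Then $\Sigma$ is connected. For every horizontal vector $e\neq0$, the function $u=\nu\cdot e$ has nonzero gradient at each of its zeros, and the zeros of $u|_{\partial\Sigma}$ are simple.
\end{lemma}

\begin{proof}
The integral of $u$ over each component of $\Sigma$ vanishes by Stokes' theorem, because $x_3=0$ on $\partial\Sigma$. Moreover $u$ does not vanish identically on a component. Otherwise $e$ would be tangent to that component and to its boundary, which contradicts compactness. By \eqref{Jacobi}, on each component $u$ is therefore a sign-changing eigenfunction of $\mathcal{I}$ with eigenvalue $0$, and the first eigenvalue is negative. Two components would give a function of mean zero with $\mathcal{I}<0$. Hence $\Sigma$ is connected.

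Suppose that $u$ has three nodal domains $D_1,D_2,D_3$. Let $u_i$ be equal to $u$ on $D_i$ and zero elsewhere. Some nonzero combination $\varphi$ of $u_1$ and $u_2$ has mean zero, and $\mathcal{I}(\varphi,\varphi)=0$ by \eqref{Jacobi}. By stability, $\varphi$ minimizes $\mathcal{I}$ among the functions of mean zero, so $L\varphi$ is constant. Since $\varphi=0$ on $D_3$, the constant is zero, and unique continuation gives $\varphi\equiv0$. This contradiction shows that $u$ has exactly two nodal domains.

We recall the local structure of the nodal set. In coordinates isothermal for the principal part of $L$, the theorem of Hartman-Wintner \cite{HW} says that near an interior zero $u$ is asymptotic, together with its gradient, to a nonzero homogeneous harmonic polynomial of some degree $k\geq1$. So $2k$ nodal arcs issue from this point. At a boundary zero we use isothermal coordinates on a half disc, multiply $u$ by a positive function to turn its Robin condition into the Neumann condition, and reflect evenly. The same theorem then applies, and the polynomial is a multiple of $\varrho^k\cos k\theta$ in polar coordinates. Thus the boundary zeros are isolated, and $k$ arcs enter $\Sigma$ at a zero of order $k$.

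Each boundary circle is a closed plane curve whose normal is proportional to $\nu'\neq0$. Hence $u$ changes sign along it, and has at least two zeros on it. Collapse each boundary circle to a point. As the genus is zero, we obtain a sphere. The nodal set becomes a finite graph on this sphere, all of whose vertices have degree at least $2$. By Euler's formula the number of nodal domains is
$$1+\#\{\hbox{components of the graph}\}+\frac12\sum_{\rm vertices}(\deg-2).$$
Since this number is $2$, every vertex has degree $2$. So $k=1$ at every zero of $u$, which is the assertion.
\end{proof}

Before going on, we record the formulas which are needed at a pole. Suppose that the surface is strongly convex near a point where $\nu=e_3$. Parametrize it by $\xi\in\R^2$, where $\nu$ is proportional to $(\xi,1)$. Let $h(\xi)=x(\xi)\cdot(\xi,1)$ and $k(\xi)=\gamma(\xi,1)$. Then
$$x=(\nabla h,\;h-\xi\cdot\nabla h),\qquad z=(\nabla k,\;k-\xi\cdot\nabla k),$$
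and $H=\tr\big(D^2k\,(D^2h)^{-1}\big)$. Define
$$r=H\,D^2h-D^2k.$$
If $\kappa_1,\kappa_2>0$ are the eigenvalues of $D^2k\,(D^2h)^{-1}$, then those of $r\,(D^2h)^{-1}$ are $\kappa_2,\kappa_1$. The cofactor matrix of a Hessian is divergence free, and $\nabla H=\varepsilon\,D^2h\,\xi$. Hence
\begin{equation}\label{pole}
\begin{gathered}
r>0,\qquad\det r=\det D^2k,\qquad\nabla Y=-r\xi,\\
\div(\cof r)=\varepsilon\det(D^2h)\,\xi=\frac{\varepsilon}{H^2}\det(r+D^2k)\,\xi.
\end{gathered}
\end{equation}

\begin{proposition}\label{P2}
Let $\Sigma$ be as in Lemma \ref{nodal}. Then $\Sigma$ is a disc, its highest point $o$ is its only pole, and $\Sigma$ is strongly convex near $o$. Moreover $H>0$ on $\Sigma$, and
$$(\omega,Y):\Sigma\setminus\{o\}\to\mathbb{S}^1\times[0,Y(o))$$
is a diffeomorphism. As $Y\to Y(o)$, we have $p\to+\infty$.
\end{proposition}

\begin{proof}
At a point which is not a pole, we apply Lemma \ref{nodal} with $e$ equal to the value of $e_\omega$ at that point. We find that $d\omega\neq0$, and that the restriction of $d\omega$ to $\partial\Sigma$ does not vanish either. At a pole all the functions $\nu\cdot e$ vanish. By the lemma, $(\nu_1,\nu_2)$ are local coordinates there. In particular there are finitely many poles.

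The unit tangent field of the level curves of $\omega$ is thus defined away from the poles, and it is transversal to $\partial\Sigma$. It has index $+1$ at each pole, being radial in the coordinates $(\nu_1,\nu_2)$. Capping off the boundary circles and applying the Poincar\'e-Hopf theorem, we get
$$\#\{\hbox{poles}\}+\#\{\hbox{boundary circles}\}=2.$$
A highest point $o$ is a pole with $\nu=e_3$, and $\partial\Sigma\neq\emptyset$ by \eqref{force}. So both numbers equal $1$. At $o$ the second fundamental form is nonnegative and nondegenerate, hence positive. It follows that $H=\mu-x_3\geq H(o)>0$.

By Proposition \ref{P1} and \eqref{pole}, the only critical point of $Y$ is a nondegenerate local maximum at $o$. Since $Y=0$ on $\partial\Sigma$, we have $0<Y<Y(o)$ at all other interior points, and the level sets $\{Y=c\}$, $0\leq c<Y(o)$, are circles. On each of them $\omega$ is a covering map onto $\mathbb{S}^1$. Its degree is $\pm1$ for $c$ close to $Y(o)$, and hence for all $c$. So $(\omega,Y)$ is a bijective local diffeomorphism. The last assertion holds because $\nu(o)=e_3$.
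\end{proof}

\section{The comparison principle and convexity}

In this section a \emph{cap} means the free surface of a stable equilibrium of genus zero. We compare a cap $\Sigma_1$ with a surface $\Sigma_2$ which is either a cap or $\partial W$. The quantities belonging to $\Sigma_i$ carry the index $i$. The case $\Sigma_2=\Sigma_1$ is allowed. Consider the nonempty compact set
$$\mathcal{C}=\{(x,y)\in\Sigma_1\times\Sigma_2:\ \hbox{the normals at $x$ and $y$ are equal}\},$$
and let
$$c=\max_{(x,y)\in\mathcal{C}}\big(Y_1(x)-Y_2(y)\big).$$

\subsection{Interior maxima}

\begin{lemma}\label{max}
The maximum $c$ is not attained at a pair of interior points $(x,y)$ with
\begin{equation}\label{order}
\frac{\varepsilon_1}{H_1(x)^2}>\frac{\varepsilon_2}{H_2(y)^2}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that it is. By Proposition \ref{P2} the common normal is not $-e_3$. There are two cases.

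\emph{Case 1: the common normal is not $e_3$.} By Proposition \ref{P2} and Example \ref{exam}, each $p_i$ is defined on $\mathbb{S}^1\times J_i$ for an interval $J_i$. The pair $(x,y)$ has coordinates $(\omega_0,s_0+c)$ and $(\omega_0,s_0)$, where $s_0+c$ and $s_0$ are interior points of $J_1$ and $J_2$. The set
$$\{(\omega,t,s)\in\mathbb{S}^1\times J_1\times J_2:\ t-s>c\}$$
is nonempty and connected. By the definition of $c$, the function $p_1(\omega,t)-p_2(\omega,s)$ does not vanish on it. This function is positive when $s=s_0$ and $t$ is close to $\sup J_1$. Hence it is positive on the whole set. By continuity,
$$\psi(\omega,s):=p_1(\omega,s+c)-p_2(\omega,s)\geq0$$
near $(\omega_0,s_0)$, and $\psi(\omega_0,s_0)=0$. At this point the two functions have the same value and the same first derivatives. Subtracting the equations \eqref{eq}, we obtain there
$$\Theta\,\psi_{ss}+\psi_{\omega\omega}+\Big(\frac{\varepsilon_1}{H_1^2}-\frac{\varepsilon_2}{H_2^2}\Big)N=0.$$
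The first two terms are nonnegative and the last one is positive, a contradiction.

\emph{Case 2: the common normal is $e_3$.} Both surfaces are strongly convex near these points, so we may use \eqref{pole}. The function $U(\xi)=Y_1(\xi)-Y_2(\xi)$ has a local maximum at $\xi=0$. Put
$$\rho=r_1-r_2,\qquad\bar r=r_1+r_2>0,\qquad\bar Y=Y_1+Y_2.$$
Then $\nabla U=-\rho\xi$ and $\nabla\bar Y=-\bar r\xi$. Since $\det r_1=\det r_2$, we have
\begin{equation}\label{trace}
\tr\big((\cof\bar r)\rho\big)=\tr\big((\cof\rho)\bar r\big)=0.
\end{equation}
So $\bar r^{-1/2}\rho\,\bar r^{-1/2}$ is a symmetric trace free $2\times2$ matrix, and hence a multiple of an orthogonal matrix. Consequently, near $\xi=0$,
\begin{equation}\label{conf}
|\xi|\,|\rho|\leq C|\rho\xi|=C|\nabla U|.
\end{equation}
Polarizing the identity $(\cof X)X=(\det X)I$ for symmetric $2\times2$ matrices and using \eqref{trace}, we get $(\cof\bar r)\rho+(\cof\rho)\bar r=0$. Therefore
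$$(\cof\bar r)\nabla U=-(\cof\rho)\nabla\bar Y.$$
We take the divergence and use \eqref{trace} once more. This gives
$$\div\big((\cof\bar r)\nabla U\big)=\div(\cof\rho)\cdot\bar r\xi-\tr\big((\cof\rho)(D^2\bar Y+\bar r)\big).$$
Here $D^2\bar Y+\bar r=O(|\xi|)$, and by \eqref{pole},
$$\div(\cof\rho)=\Big(\frac{\varepsilon_1}{H_1^2}-\frac{\varepsilon_2}{H_2^2}\Big)\det(r_1+D^2k)\,\xi+O(|\xi|\,|\rho|).$$
In view of \eqref{order} and \eqref{conf}, there are constants $C,\delta>0$ such that
$$\tr\big((\cof\bar r)D^2U\big)+C|\nabla U|\geq\delta|\xi|^2$$
near $0$. By Hopf's strong maximum principle $U$ is constant near $0$. This contradicts the same inequality at $\xi\neq0$.
\end{proof}

\subsection{Comparison with the Wulff shape}
The next estimate shows that the normals of the contact line do not occur in the interior.

\begin{lemma}\label{Wulff}
On every cap we have $Y\leq z_3$. In particular
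\begin{equation}\label{height}
z_3\geq\tfrac14x_3^2.
\end{equation}
\end{lemma}

\begin{proof}
Take $\Sigma_2=\partial W$. By Example \ref{exam}, $c=\max_{\Sigma_1}(Y_1-z_3)$. The function $Y_1-z_3$ vanishes on $\partial\Sigma_1$. Since $\varepsilon_1=1$ and $\varepsilon_2=0$, Lemma \ref{max} shows that its maximum is not attained in the interior. Thus $c=0$. By \eqref{Y} this means that $2z_3\geq\mu x_3-\frac12x_3^2$. Since $H>0$, we have $\mu>x_3\geq0$, and \eqref{height} follows.
\end{proof}

\subsection{Comparison of two caps}

\begin{theorem}\label{comp}
Let $\Sigma_1,\Sigma_2$ be caps with $\mu_1\leq\mu_2$. Then $Y_1(x)\leq Y_2(y)$ for all $(x,y)\in\mathcal{C}$.
\end{theorem}

\begin{proof}
Suppose that $c>0$, and let it be attained at $(x,y)$. The two points have the same anisotropic normal $z$. If one of them is a boundary point, then $z_3=0$. By \eqref{height} both are then boundary points, and $c=0$. So both points are interior. Since $0<\mu_1\leq\mu_2$, formula \eqref{H2} gives
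$$H_2(y)^2-H_1(x)^2=\mu_2^2-\mu_1^2+2c>0.$$
Thus \eqref{order} holds, which contradicts Lemma \ref{max}.
\end{proof}

\begin{proposition}\label{convex}
Every cap is strongly convex up to its boundary, and the corresponding equilibrium is a convex set.
\end{proposition}

\begin{proof}
Apply Theorem \ref{comp} with $\Sigma_1=\Sigma_2=\Sigma$. It shows that points with equal normals have equal values of $Y$. So for each $\omega$ the function $p(\omega,\cdot)$ is injective. It tends to $+\infty$, and hence $\eta:=p_Y\geq0$.

Suppose that $\eta$ vanishes at an interior point. Then $\nabla\eta=0$ and $D^2\eta\geq0$ there. In \eqref{eq} we substitute $H^2=\mu^2-2Y-2\zeta(\omega,p)$ and differentiate with respect to $Y$. At this point all the terms which contain $\eta$ or $\nabla\eta$ vanish, and we are left with
$$\Theta\,\eta_{YY}+\eta_{\omega\omega}+\frac{2N}{H^4}=0.$$
This is impossible. Next, Lemma \ref{Wulff} says that $\zeta(\omega,p(\omega,Y))\geq Y$, with equality at $Y=0$. So $\zeta_p\,p_Y\geq1$ on the boundary. We conclude that $p_Y>0$ on $\Sigma\setminus\{o\}$.

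By Proposition \ref{P1} we have $\det A>0$. Since $\tr(MA)=H>0$, the matrix $A$ is positive definite. Together with Proposition \ref{P2}, this proves that $\Sigma$ is strongly convex.

The set $\overline E$ is connected because $\Sigma$ is. It is locally convex at each of its points. Indeed, near the contact line it is the intersection of $\{x_3\geq0\}$ with a region bounded by a strongly convex extension of $\Sigma$, and elsewhere the claim is clear. By the Tietze-Nakajima theorem, a closed, connected, locally convex set is convex.
\end{proof}

\section{Uniqueness and proofs of Theorems \ref{thm} and \ref{thm1}}

The comparison principle orders the caps by their multipliers. To pass from multipliers to volumes, we combine it with the balance of forces.

\begin{proposition}\label{mono}
Let $\gamma$ be elliptic, and let $E_1,E_2$ be stable equilibria of genus zero with $\mu_1\leq\mu_2$. Then $\mu_1B_1$ contains a translate of $\mu_2B_2$, and
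\begin{equation}\label{muV}
\mu_1|E_1|\geq\mu_2|E_2|.
\end{equation}
If $\mu_1=\mu_2$, then $E_1$ and $E_2$ differ by a horizontal translation.
\end{proposition}

\begin{proof}
At $Y=0$ both $p_1$ and $p_2$ equal the unique solution $p_0(\omega)$ of $\zeta(\omega,p_0)=0$. Both increase from $p_0$ to $+\infty$. By Theorem \ref{comp} we have $p_1\geq p_2$ wherever both are defined. Hence the functions
$$\ell_i(\omega)=\Theta(\omega,p_0(\omega))\,(p_i)_Y(\omega,0)$$
satisfy $\ell_1\geq\ell_2>0$.

Let $W_0=W\cap\Pi$. Denote by $h_0(\omega)$ and $h_i(\omega)$ the support functions of the plane convex bodies $W_0$ and $B_i$. Along $\partial\Sigma_i$, the points $x\in\partial B_i$ and $z\in\partial W_0$ both have outer normal $e_r$ in $\Pi$. So there $\alpha=(h_i''+h_i)\,d\omega$ and $\beta=(h_0''+h_0)\,d\omega$. Restricting \eqref{lambda} to $Y=0$, we see that $f_i=\mu_ih_i-h_0$ satisfies
$$f_i''+f_i=\ell_i.$$
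Thus $f_1$ and $f_2$ are the support functions of convex bodies $K_1$ and $K_2$, and $f_1-f_2$ is also a support function. It follows that $K_1$ contains a translate of $K_2$, and that $\mu_1B_1=K_1+W_0$ contains a translate of $\mu_2B_2=K_2+W_0$.

The right hand side of \eqref{force} equals $\int_0^{2\pi}h_0(h_i''+h_i)\,d\omega$. Therefore
\begin{align*}
|K_i|&=\frac12\int_0^{2\pi}f_i(f_i''+f_i)\,d\omega\\
&=\mu_i^2|B_i|-\mu_i\int_0^{2\pi}h_0(h_i''+h_i)\,d\omega+|W_0|=\mu_i|E_i|+|W_0|.
\end{align*}
Now \eqref{muV} follows from $|K_1|\geq|K_2|$.

If $\mu_1=\mu_2$, we may exchange the two caps in Theorem \ref{comp}. Then $p_1$ and $p_2$ are the same function on the same cylinder. By \eqref{H2}, the functions $H$ and $x_3$ agree in the coordinates $(\omega,Y)$. By \eqref{beta} and \eqref{lambda}, so do the forms $\alpha$. In view of \eqref{frame}, the two position vectors differ by a constant horizontal vector.
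\end{proof}

\noindent{\it Proof of Theorem \ref{thm1}:} The convexity is Proposition \ref{convex}. Given two stable equilibria of genus zero, we label them so that $0<\mu_1\leq\mu_2$. If $\mu_1=\mu_2$, they are horizontal translates by Proposition \ref{mono}. If $\mu_1<\mu_2$, then \eqref{muV} gives $|E_1|>|E_2|$. Moreover $B_1$ contains a translate of $(\mu_2/\mu_1)B_2$, and hence one of $B_2$. This proves all the assertions.\qed

\

\noindent{\it Proof of Theorem \ref{thm}:} Part (i) follows from Propositions \ref{exist} and \ref{genus} and Theorem \ref{thm1}.

For (ii) we take $w=e_3$. Then $W^+$ is the subgraph of a concave function over its base. So the union $\hat W$ of $W^+$ and its mirror image in $\Pi$ is a convex body, with the origin in its interior. Let $\hat\gamma$ be its support function and $\hat\E$ the corresponding energy. If $\nu_3\geq0$, then $\hat\gamma(\nu)=\max_{z\in W^+}z\cdot\nu\leq\gamma(\nu)$. Hence Lemma \ref{shake} gives
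\begin{equation}\label{hat}
\hat\E(E^\downarrow)\leq\E(E^\downarrow)\leq\E(E)
\end{equation}
for every competitor $E$.

Choose elliptic tensions $\gamma_j$, even in $\nu_3$, which converge to $\hat\gamma$ uniformly on the unit sphere. Their Wulff shapes $W_j$ are symmetric about $\Pi$, so part (i) applies to them. Let $E_j$ be the convex minimizers of volume $v$. They touch $\Pi$ and have bounded perimeters. Being convex and of fixed volume, they have bounded diameters. After horizontal translations, a subsequence converges in the Hausdorff distance to a convex body $E_*$ of volume $v$. By lower semicontinuity, $E_*$ minimizes $\hat\E$. In view of \eqref{hat}, it remains to show that $\E(E_*)=\hat\E(E_*)$.

Let $x\in\partial E_*$ be a point with $x_3>0$ at which the normal $\nu$ is unique. Take $x_j\in\partial E_j$ with $x_j\to x$. The normals at $x_j$ converge to $\nu$. Along a subsequence the anisotropic normals, which lie in $\partial W_j$, converge to a point $z\in\hat W$ with $z\cdot\nu=\hat\gamma(\nu)$. The estimate \eqref{height} does not depend on the tension, so $z_3\geq\frac14x_3^2>0$. Thus $z$ maximizes the linear function $y\mapsto y\cdot\nu$ on $W^+$, which is a neighborhood of $z$ in $W$. By convexity it maximizes this function on $W$, that is, $\gamma(\nu)=\hat\gamma(\nu)$. This holds almost everywhere on the free surface of $E_*$. Hence $\E(E_*)=\hat\E(E_*)$, and $E_*$ is a convex minimizer of $\E$.\qed

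\end{document}
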